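\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Slice}{\operatorname{Slice}}

\begin{document}
\title[Calkin algebras of spaces with the Daugavet property]{Every unital Banach algebra on $\ell_1$ is the Calkin algebra of a space with the Daugavet property}
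\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real unital Banach algebra $A$ that is finite-dimensional or linearly isomorphic to $\ell_1$, we construct a separable Banach space with the Daugavet property on which every operator is, in a unique way, an element of $A$ plus a nuclear operator. In particular, all finite-dimensional unital algebras and all convolution algebras of countable monoids are Calkin algebras.
\end{abstract}

\maketitle

\section{Introduction}

In 1963 Daugavet \cite{Daug} noticed that every compact operator $T$ on $C[0,1]$ satisfies
\begin{equation}\label{eqDE}
\|\Id+T\|=1+\|T\|.
\end{equation}
A Banach space $X$ has the \emph{Daugavet property} \cite{KSSW} if \eqref{eqDE} holds for all operators of rank one on $X$. It then holds for all weakly compact operators. Spaces and algebras below are real unless stated otherwise. We write $L(X)$ and $K(X)$ for the algebras of bounded and of compact operators on $X$.

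For $x^*\in S_{X^*}$ and $\alpha>0$ put $\Slice(x^*,\alpha)=\{x\in B_X\colon x^*(x)>1-\alpha\}$. We will use the following characterization from \cite{KSSW}:
\begin{enumerate}[(i)]
\item $X$ has the Daugavet property if and only if $\sup_{s\in S}\|x-s\|=2$ for all $x\in S_X$ and all slices $S$ of $B_X$.
\end{enumerate}
Some formally weaker conditions turned out to give the same class of spaces. Kadets \cite{Kad} showed this for the diametral strong diameter two property, and Langemets \cite{Lang} for the identity $\|\Id+T^2\|=1+\|T^2\|$ on operators of rank one (when $\dim X>1$).

These results describe how small operators are placed with respect to the identity. It is natural to ask what the remaining operators on such a space can look like, that is, what its \emph{Calkin algebra} $L(X)/K(X)$ can be. A first step was made by Koszmider, Mart\'in and Mer\'i.

\begin{definition}[{\cite{KMM}}]
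A Banach space $X$ is \emph{extremely non-complex} if $\|\Id+T^2\|=1+\|T^2\|$ for every $T\in L(X)$.
\end{definition}

Their examples are non-separable $C(K)$ spaces. They remark in \cite[Section~1]{KMM} that they could not find a space with the Daugavet property on which every operator is a scalar plus a strictly singular operator.

Even without geometric requirements, it is hard to prescribe a Calkin algebra. Gowers and Maurey \cite{GM} prescribed certain algebras generated by spreads, modulo strictly singular operators. Argyros and Haydon \cite{AH} constructed a space with one-dimensional Calkin algebra. Their method gave the truncated polynomial algebras and the convolution algebra $\ell_1(\mathbb N_0)$ (Tarbard \cite{Tar}, who asked which algebras can occur), the finite-dimensional semisimple complex algebras (Kania and Laustsen \cite{KL}), and $C(K)$ for compact metric $K$ (Motakis \cite{Mot}).

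One can also ask how small the ideal $K(X)$ can be. Recall that $T$ is \emph{nuclear}, $T\in N(X)$, if $T=\sum x_n^*\otimes x_n$ with $\sum\|x_n^*\|\|x_n\|<\infty$. Pisier \cite{Pis83} constructed an infinite-dimensional space on which every norm limit of finite rank operators is nuclear. This left open whether $K(X)=N(X)$ is possible in infinite dimensions, see \cite[Chapter~10]{Pis86} and \cite{John}.

The aim of this article is to prescribe the Calkin algebra, the ideal of compact operators and the Daugavet property simultaneously. For \emph{every} unital Banach algebra $A$ that is finite-dimensional or linearly isomorphic to $\ell_1$, we construct a separable space $X$ with the Daugavet property such that
\[
L(X)=A\oplus N(X),\qquad K(X)=N(X)
\]
(Theorem \ref{ThMain}). The multiplication of $A$ is arbitrary, so this is a Banach space counterpart of Corner's realization theorem for endomorphism rings \cite{Cor}. Among the consequences, there is one such $X$ for which every separable unital Banach algebra is a quotient of $L(X)$. The case $A=\R$ settles the questions from \cite{KMM} and \cite{Pis86} just mentioned. We do not solve Tarbard's problem for arbitrary separable algebras: the $\ell_1$-structure of $A$ is used throughout.

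Several ingredients are borrowed. Push-outs along maps of small norm, the preservation of cotype~$2$, and the duality argument in Lemma \ref{LemNuc} come from Kisliakov \cite{Kis} and Pisier \cite{Pis83}. Lemma \ref{LemHilb} adapts an argument of Bourgain and Pisier \cite{BP}. The space $D$ of Lemma \ref{LemD} follows Bourgain and Rosenthal \cite{BR} and Kadets and Werner \cite{KW}. The inequality that distinguishes Schatten classes from $L_1$ goes back to Gordon and Lewis \cite{GL} and Pisier \cite{Pis78}. To these we add a truncation procedure that passes from a Euclidean system of vectors to a much larger one with little loss. At the end of this procedure we place a Schatten class, which serves as a label that the rest of the space cannot imitate.

\section{Blocks and attachments}

Let $g_i$, $g'_j$, $g_{ij}$ be independent standard Gaussian variables. A \emph{chaos} in a Banach space $Y$ is a random vector of the form $\sum_{i\le r}g_iy_i$ or $\sum_{i,j\le r}g_ig'_jy_{ij}$. Whenever we modify or decompose a chaos, all terms have the same form as the original one. Let $c(Y)$ and $\alpha_r(Y)$ be the best constants in
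\[
\Big(\sum_i\|y_i\|^2\Big)^{1/2}\le c(Y)\,\E\Big\|\sum_i g_iy_i\Big\|,\qquad
\E\Big\|\sum_{i,j\le r}g_{ij}y_{ij}\Big\|\le\alpha_r(Y)\,\E\Big\|\sum_{i,j\le r}g_ig'_jy_{ij}\Big\|.
\]
These constants do not increase when we pass to a subspace or to $L_1(\mu;Y)$. For $Y=\R$, and hence for subspaces of $L_1$, they are at most $\sqrt{\pi/2}$.

For $u\colon\ell_2^m\to Y$ put $\ell(u)=\E\|\sum g_iue_i\|$. This quantity is invariant under orthogonal transformations of $\ell_2^m$ and does not increase under restriction to a subspace. If $\pi_2$ denotes the $2$-summing norm, then every operator $S\colon X\to Y$ satisfies
\begin{equation}\label{eqpi2}
\sup_{\|u\|\le1}\ell(Su)\le\pi_2(S)\le c(Y)\sup_{\|u\|\le1}\ell(Su),
\end{equation}
where $u$ runs over operators $\ell_2^m\to X$, $m\in\mathbb N$.

We need three known facts on the Schatten classes $S_p^N$ of real $N\times N$ matrices. All constants in them are absolute.
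\begin{itemize}
\item For $1\le p\le2$ the space $S_p^N$ has type $p$ and cotype $2$, and for $2\le p\le 3$ it has type $2$ \cite{TJ74}.
\item Consequently, for $3/2\le p\le 2$ it is $K$-convex: the orthogonal projection onto the span of the $g_i$ is bounded on $L_2(S_p^N)$ (see \cite{TJ}).
\item There is $\gamma\in(0,1)$ such that, for each $N$, the inequality $\|z\|_{S_1}\ge\gamma\sqrt N\|z\|_{S_2}$ holds on some subspace of dimension at least $\gamma N^2$ \cite{FLM}.
\end{itemize}
By H\"older's inequality, on this subspace
\begin{equation}\label{eqFLM}
\|z\|_{S_p}\ge\gamma N^{1/p-1/2}\|z\|_{S_2}\qquad(1\le p\le2).
\end{equation}

The next lemma is the source of the Daugavet property.

\begin{lemma}[cf.\ \cite{BR,KW}]\label{LemD}
There are a probability space $\Omega$ and finite-dimensional subspaces $\R=D_0\subset D_1\subset\ldots$ of $L_1(\Omega)$ with the following properties.
\begin{enumerate}[(a)]
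\item The unit ball of $D=\overline{\bigcup D_n}$ is totally bounded in measure.
\item For each $n\ge1$ there are finitely many functions $f_{n,j}\ge0$ of mean $1$, independent of $D_{n-1}$, such that $f_{n,j}D_{n-1}\subset D_n$, $\PP(f_{n,j}>2^{-n})\le2^{-n}$, and the arithmetic mean of the $f_{n,j}$ is within $2^{-n}$ of $1$ in $L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\eps\le1/8$, and let $\theta$ be a symmetric $p$-stable variable with $\E|\theta|=1$. Since $\theta\to0$ in probability as $p\downarrow1$, we may fix $p>1$ with $\PP(|\theta|>\eps/16)\le\eps/2$. Take independent copies $f_j$ of $|\theta|$, sufficiently many for their arithmetic mean to be within $\eps$ of $1$, and put $F=\operatorname{span}\{1,f_j\}$. We claim that for each $h=a_0+\sum a_jf_j\in F$ there is a constant $h_0$ with
\begin{equation}\label{eqconst}
\PP(|h-h_0|>\eps\|h\|_1)\le\eps.
\end{equation}

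Let $h'=a_0+\sum a_jf'_j$ be an independent copy of $h$, and let $r_j$ be independent random signs. Then $h-h'$ is distributed as $\sum a_jr_j(f_j-f_j')$, and $\sum a_jr_jf_j$ as $\|a\|_p\theta$, where $a=(a_j)_{j\ge1}$. Hence $\PP(|h-h'|>\eps\|a\|_p/8)\le\eps$. Next, $\E|s-f_j'|\ge s/4$ for all $s\ge0$. For $s\ge2$ this is clear, and for $s\le2$ it follows from $\E(f'_j-2)_+\ge1/2$. Jensen's inequality and the contraction principle give
\[
2\|h\|_1\ge\E\Big|\sum a_jr_j|f_j-f'_j|\Big|\ge\frac14\,\E\Big|\sum a_jr_jf_j\Big|=\frac14\|a\|_p.
\]
So a suitable value of $h'$ can be taken as $h_0$.

Now let $\Omega=\prod\Omega_n$. Construct $F_n\subset L_1(\Omega_n)$ as above with $\eps=\delta_n/\dim D_{n-1}$, where $\delta_n=2^{-n-2}$, and put $D_n=D_{n-1}\otimes F_n$. Then (b) holds. Regard $x\in D_n$ as a function from $\Omega_n$ to $D_{n-1}$ and apply \eqref{eqconst} to its coordinates in an Auerbach basis. We get $x'\in D_{n-1}$ such that $\|x(\omega_n)-x'\|\le\delta_n\|x\|$ outside a set of probability at most $\delta_n$. Therefore
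\[
\|x'\|\le(1+3\delta_n)\|x\|,\qquad \int_\Omega\min\{|x-x'|,1\}\le\delta_n(1+\|x\|).
\]
Iterating, we approximate $B_D$ in measure, as well as we wish, by bounded subsets of the spaces $D_n$. This proves (a).
\end{proof}

For a finite-dimensional space $W$, denote by $W(D)$ the subspace of $L_1(\Omega;W)$ formed by the functions with coordinates in $D$. We identify $W$ with the constant functions. Fix a non-empty, at most countable set $I$.

\begin{definition}
A \emph{basic pair} is a pair of spaces $Z\subset W$ of one of three kinds.
\begin{itemize}
\item \emph{Free pair}: $W=\ell_2^n$, $Z=\{0\}$.
\item \emph{Truncation pair} with integer parameters $m\ge1$, $K\ge2$: put $N=Km$ and $t=\sqrt{2\ln K}$. Then $W=\R^N\times\R^N$ with the norm $\|(f,f')\|=t\|f\|_1+\sqrt m\,\|f'\|_2$, and $Z$ is the diagonal.
\item \emph{Schatten pair} with parameters $m\ge1$, $p\in[3/2,2)$: put $N=\lceil\sqrt{m/\gamma}\,\rceil$. Then $W=S_p^N$, and $Z$ is an $m$-dimensional subspace on which \eqref{eqFLM} holds.
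\end{itemize}
The \emph{block} of the pair is the space $\W=\ell_1(I;W(D))$, with the distinguished subspace $\Z=\ell_1(I;Z)$.
\end{definition}

\begin{lemma}\label{LemBlocks}
There are absolute constants $c_0,L\ge1$ such that every block has the following properties.
\begin{enumerate}[(a)]
\item $c(\W)\le c_0$. Moreover, $\alpha_r(\W)\le c_0$ for free and truncation pairs, and $\alpha_r(\W)\le c_0\min\{N,r^{2/p-1}\}$ for Schatten pairs.
\item For every chaos $\xi$ in $\W$ there is a chaos $\zeta$ in $\Z$ with $\E\|\xi-\zeta\|\le L\,\E\dist(\xi,\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It is enough to consider $W$. For the first two kinds, $W$ embeds isometrically into $L_1$. The space $S_p^N$ has cotype $2$ and is $N$-isomorphic to a Hilbert space. Also, type $p$, H\"older's inequality and two applications of cotype $2$ give, with absolute constants $C,C'$,
\[
\E\Big\|\sum_{i,j\le r}g_{ij}y_{ij}\Big\|\le Cr^{2/p-1}\Big(\sum\|y_{ij}\|^2\Big)^{1/2}\le C'r^{2/p-1}\,\E\Big\|\sum g_ig'_jy_{ij}\Big\|.
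\]

(b) We first treat $Z\subset W$. For a free pair there is nothing to prove.

For a truncation pair, $\dist((f,f'),Z)=\nu(f-f')$, where
\[
\nu(h)=\inf\{t\|a\|_1+\sqrt m\|b\|_2\colon h=a-b\}
\]
is a lattice norm. Let $\xi=(\xi',\xi'')$, let $\varphi_1,\ldots,\varphi_N$ be the coordinates of $\varphi=\xi'-\xi''$, and put $\sigma_i=\|\varphi_i\|_{L_2}$. Since $\E|\varphi_i|\ge\frac2\pi\sigma_i$, we have $\E\,\nu(\varphi)\ge\frac2\pi\nu(\sigma)$. Take an optimal decomposition $\sigma=a-b$. The chaos
\[
\big((a_i\varphi_i/\sigma_i)_i,\ (b_i\varphi_i/\sigma_i)_i\big),
\]
with zero entries where $\sigma_i=0$, differs from $\xi$ by a chaos in $Z$. Its expected norm is at most $\nu(\sigma)$.

For a Schatten pair, choose measurably a point $z\in Z$ nearest to $\xi$. Let $\mathcal R$ be the orthogonal projection onto the chaoses of the given form, and put $\zeta=\mathcal Rz$. Then $\xi-\zeta=\mathcal R(\xi-z)$. By $K$-convexity, used once or twice, the $L_2$-norm of $\xi-\zeta$ is at most a constant times that of $\dist(\xi,Z)$. By Kahane's inequality in $W/Z$, used once or twice, the latter is at most a constant times $\E\dist(\xi,Z)$.

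For $w\in W(D)$, its mean $\bar w$ over $\Omega$ satisfies $\dist(\bar w,Z)\le\dist(w,Z)$ and $\|w-\bar w\|\le2\dist(w,Z)$. So the assertion passes to $Z\subset W(D)$ with the constant increased by $2$. It passes to $\ell_1$-sums coordinatewise.
\end{proof}

From now on $\eta=1/(4L)$.

\begin{definition}
Let $Y$ be a Banach space, $\W$ a block, and $v\colon\Z\to Y$ an operator with $\|v\|\le\eta$. The space obtained by \emph{attaching} $\W$ to $Y$ along $v$ is
\[
P=(Y\oplus_1\W)/\{(vz,-z)\colon z\in\Z\}.
\]
A \emph{chain} is a finite or infinite sequence $Y_0,Y_1,\ldots$ in which each $Y_j$ is obtained by attaching a block $\W_j$ to $Y_{j-1}$. Its \emph{limit} is the completion of $\bigcup Y_j$.
\end{definition}

Denote by $[w]$ the image of $w\in\W$ in $P$. Then $[z]=vz$ for $z\in\Z$, and
\begin{equation}\label{eqnorm}
\|y+[w]\|=\inf_{z\in\Z}\big(\|y+vz\|+\|w-z\|\big).
\end{equation}
In particular $Y\subset P$ isometrically, which justifies the last definition. Formula \eqref{eqnorm} also gives two rules for a closed subspace $E\subset Y$.
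\begin{itemize}
\item[(Q1)] $P/E$ is obtained by attaching $\W$ to $Y/E$ along the composition of $v$ with the quotient map.
\item[(Q2)] If $v(\Z)\subset E$, then $E+[\W]$ is closed and $P/(E+[\W])=Y/E$ isometrically.
\end{itemize}

\begin{lemma}\label{LemChain}
Let $Y$ be the limit of a chain, $\xi$ a chaos in $Y$, and $\eps>0$. Then there are a chaos $\xi_0$ in $Y_0$ and finitely many chaoses $\xi_j$ in $\W_j$ such that the coefficients of $\xi-\xi_0-\sum[\xi_j]$ have norms less than $\eps$ and
\[
\E\|\xi_0\|+\sum\E\|\xi_j\|\le2L\,\E\|\xi\|+\eps.
\]
Consequently, $c(Y)\le2L\sup\{c(Y_0),c(\W_1),c(\W_2),\ldots\}$, and the same holds for each $\alpha_r$.
\end{lemma}

\begin{proof}
Consider one attachment. Since $\|vz\|\le\eta\|w\|+\eta\|w-z\|$, formula \eqref{eqnorm} gives
\[
\|y+[w]\|\ge\|y\|-\eta\|w\|+(1-\eta)\dist(w,\Z).
\]
By Lemma \ref{LemBlocks}(b), a chaos in $P$ can be written as $\xi=\xi'+[\xi'']$ with $\xi'$ in $Y$ and $\E\|\xi''\|\le L\,\E\dist(\xi'',\Z)$. Hence
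\[
\E\|\xi\|\ge\E\|\xi'\|+\Big(\frac{1-\eta}L-\eta\Big)\E\|\xi''\|\ge\E\|\xi'\|+\frac1{2L}\E\|\xi''\|.
\]
The coefficient of $\E\|\xi'\|$ is $1$, so this inequality can be iterated along the chain without loss. Approximation gives the first assertion, and the triangle inequality gives the second.
\end{proof}

\section{Geometry of the limit space}

In this section $X$ is the limit of an infinite chain with $Y_0=\{0\}$. For $i\in I$, we write $b_i\otimes f$ for the element of a block that equals $f$ at the coordinate $i$ and vanishes elsewhere.

\begin{lemma}\label{LemDaug}
$X$ has the Daugavet property.
\end{lemma}

\begin{proof}
Fix a block $\W$ of the chain, an index $i\in I$, and a sequence $f_n\in W(D)$ that tends to $0$ in measure and has constant norm $\theta$. Put $h_n=[b_i\otimes f_n]$. We claim that
\begin{equation}\label{eqorth}
\lim_n\|e+h_n\|=\|e\|+\theta\qquad(e\in X).
\end{equation}

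Observe that if $w$ in \eqref{eqnorm} is supported on a finite set $J\subset I$, then deleting the coordinates of $z$ outside $J$ does not increase the expression. So the infimum may be taken over a bounded subset of the finite-dimensional space $\ell_1(J;Z)$. At the step where $\W$ is attached, we have $\|w-z+b_i\otimes f_n\|\to\|w-z\|+\theta$, uniformly for $z$ in compact sets. This proves \eqref{eqorth} for all $e=y+[w]$ with finitely supported $w$, hence for all $e$ in that space. At each later step we argue in the same way, using $\|y+vz+h_n\|\to\|y+vz\|+\theta$. The claim follows by density.

Now let $x\in S_X$ and $S=\Slice(x^*,\alpha)$, with $\alpha$ as small as we wish. The ball $B_X$ is the closed convex hull of the images of the unit balls of the blocks. So $S$ contains a vector $[b_i\otimes f]$, where $\|f\|\le1$ and $f$ has coordinates in some $D_r$. By Lemma \ref{LemD}(b), for each large $n$ there is $j(n)$ such that $h_n=[b_i\otimes ff_{n,j(n)}]\in S$. The functions $ff_{n,j(n)}$ tend to $0$ in measure and have norm $\|f\|>1-\alpha$. By \eqref{eqorth}, $\lim\|x-h_n\|>2-\alpha$, which verifies the characterization (i).
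\end{proof}

\begin{lemma}\label{LemHilb}
Every operator from a Hilbert space to $X$ is compact.
\end{lemma}

\begin{proof}
Put $\mu(e,x)=\frac12(\|e+x\|+\|e-x\|)$, so that $\mu(e,x)\ge\max\{\|e\|,\|x\|\}$. Call a finite-dimensional subspace $F$ of a space $Y$ \emph{$\eps$-good} for $e\in Y$ if
\begin{equation}\label{eqgood}
\mu(e,x)\ge\|e\|+\tfrac12\dist(x,F)-\eps\qquad(x\in Y).
\end{equation}
The inequality is automatic when $\|x\|\ge2\|e\|$. Call $Y$ \emph{good} if such an $F$ exists for all $e$ and all $\eps>0$. It suffices to check this for a dense set of vectors $e$. In a good space, one $F$ can be chosen for all $e$ in a given compact set.

First, $W(D)$ is good whenever $\dim W<\infty$. Otherwise there are $e$, $\eps$ and a bounded sequence $(x_n)$ such that $x_n$ violates \eqref{eqgood} for $F=\operatorname{span}\{x_1,\ldots,x_{n-1}\}$. By Lemma \ref{LemD}(a), we may assume that $x_n\to x\in L_1(\Omega;W)$ in measure and $\|x_n-x\|\to\theta$. Then $\mu(e,x_n)\to\mu(e,x)+\theta\ge\|e\|+\theta$, while $\limsup\|x_n-x_{n-1}\|\le2\theta$. This is a contradiction.

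Next, let $Y$ be good and let $P$ be obtained by attaching $\W$ along $v$. Take $e=y+[w]$ with $w$ supported on a finite set $J$, and let $\|x\|\le2\|e\|$. Choose representations of $e+x$ and $e-x$ that are optimal up to $\eps'\in(0,1)$. They can be written as
\[
e\pm x=(y+vz\pm y')+[w-z\pm w'],
\]
where $x=y'+[w']$, $z\in\Z$ and $\|z\|\le\|w\|+3\|e\|+1$. Split $z=z_1+z_2$ and $w'=w_1'+w_2'$ into the parts on $J$ and off $J$. Then
\begin{align*}
\mu(e,x)+\eps'&\ge\mu(y+vz,y')+\mu(w-z_1,w_1')+\mu(z_2,w_2')\\
&\ge\mu(y+vz_1,y')+\mu(w-z_1,w_1')+\tfrac12\|w_2'\|,
\end{align*}
because $\|vz_2\|\le\frac12\|z_2\|$ and $\mu(z_2,w_2')\ge\frac12(\|z_2\|+\|w_2'\|)$. The vector $z_1$ stays in a compact set that depends only on $y$ and $w$, and $\ell_1(J;W(D))$ is good by the first part. So there are finite-dimensional subspaces $F_1\subset Y$ and $F_2\subset\W$, independent of $x$, for which the right-hand side is at least
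\[
\|y+vz_1\|+\|w-z_1\|+\tfrac12\dist(x,F_1+[F_2])-2\eps.
\]
Since $\|y+vz_1\|+\|w-z_1\|\ge\|e\|$, the space $P$ is good. When $e\in Y$ we can take $J=\emptyset$. The same computation then shows that a subspace that is $\eps$-good for $e$ in $Y$ remains $\eps$-good in $P$. Therefore $X$ is good.

Suppose that $u$ is a non-compact contraction from a Hilbert space to $X$. Then there are $\delta>0$ and an orthonormal sequence $(h_n)$ with $\|uh_n\|\ge2\delta$. Since $(uh_n)$ is weakly null, $\liminf\dist(uh_n,F)\ge\delta$ for every finite-dimensional $F$. Hence, for every $e\in X$, we have $\max_\pm\|e\pm uh_n\|\ge\|e\|+\delta/3$ for all large $n$. By induction we find signs and indices $n_1<n_2<\ldots$ with
\[
r\delta/3\le\Big\|\sum_{i\le r}\pm uh_{n_i}\Big\|\le\sqrt r
\]
for all $r$, which is impossible.
\end{proof}

\section{The construction}

Let $A$ be a unital Banach algebra whose underlying space is $\ell_1(I)$, with unit vector basis $(b_i)$. We do not require the unit $\one$ to have norm one, and we put $\kappa=\|\one\|$. Constants denoted by $C_0,C_1,\ldots$ depend only on $\kappa$. A \emph{module} is a Banach space with a unital left action of $A$ such that $\|ax\|\le\|a\|\|x\|$.

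For a Banach space $V$, we write $A\otimes V=\ell_1(I;V)$. This is a module, and $\|a\otimes f\|=\|a\|\|f\|$. In particular, all blocks are modules. An operator $u$ from $V$ to a module $Y$ induces the module map
\[
\hat u\colon A\otimes V\to Y,\qquad \hat u(a\otimes f)=a\cdot uf,\qquad\|\hat u\|\le\|u\|.
\]
Let $Z\subset W$ be a basic pair and $u\colon Z\to Y$ a contraction. Attaching the block along $\eta\hat u$ produces a module in which $Y$ and $[\W]$ are submodules. In this module, $w\mapsto\eta^{-1}[\one\otimes w]$ is an extension of $u$ to $W$ of norm at most $\kappa/\eta$.

Let $U\subset Y$ be a finite-dimensional subspace. To \emph{saturate} $U$ by the pair $Z\subset W$, take a finite $\frac12$-net in the unit ball of $L(Z,U)$, and successively attach one copy of the block along $\eta\hat u$ for each $u$ in the net. Let $U'$ be the span of $U$ and of the ranges of the resulting extensions. The unit ball of $L(Z,U)$ lies in twice the convex hull of the net. So, with $C_0=2\kappa/\eta$,
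\begin{equation}\label{eqext}
\text{every }u\colon Z\to U\text{ has an extension }\tilde u\colon W\to U'\text{ with }\|\tilde u\|\le C_0\|u\|.
\end{equation}

\begin{definition}
Let $w\colon\ell_2^m\to Y$, $k\in\mathbb N$ and $p\in[3/2,2)$. Put $m_i=2^{i(i+1)/2}m$ and $U_0=w(\ell_2^m)$. For $i=0,\ldots,k-1$, saturate $U_i$ by the truncation pair with parameters $m_i$ and $K=2^{i+1}$, and put $U_{i+1}=U_i'$. Finally, saturate $U_k$ by the Schatten pair with parameters $m_k$ and $p$, and put $U_{k+1}=U_k'$. We call this finite chain the \emph{tower} over $w$ with parameters $k,p$. Its \emph{size} is $N=\lceil\sqrt{m_k/\gamma}\,\rceil$.
\end{definition}

\begin{lemma}\label{LemTower}
There are constants $C_1,C_2$ and an increasing function $\Gamma$, depending only on $\kappa$, with the following property. Consider a tower over $w$ as above and put $\delta=1/p-1/2$. If $R\colon U_{k+1}\to V$ is a contraction and $c(V)\le c$, then
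\[
\ell(Rw)\le\|w\|\Big(\Gamma(c)+(C_1c)^k\min\big\{2^{-k(k+1)/4}\pi_2(R),\ C_2\,\alpha_N(V)\sqrt m\;m_k^{-\delta/2}\big\}\Big).
\]
\end{lemma}

\begin{proof}
Put $\beta_i=\sup\ell(Ru)$, the supremum being taken over all contractions $u\colon\ell_2^{m_i}\to U_i$.

Fix $i<k$ and such a $u$. Let $Z\subset W$ be the corresponding truncation pair, with $K=2^{i+1}$, $t_i=\sqrt{2\ln K}$ and $n=Km_i=m_{i+1}$. We identify $Z$ with $\R^n$ normed by $t_i\|f\|_1+\sqrt{m_i}\|f\|_2$. Let $G\colon Z\to\ell_2^{m_i}$ be a standard Gaussian matrix, and let $g$ be a standard Gaussian vector in $\R^n$. Truncating $g$ at the level $t_i$ and using $\E(|g_1|-t_i)_+^2\le e^{-t_i^2/2}=1/K$, we get
\[
\E\|g\|_{Z^*}\le1+m_i^{-1/2}\,\E\big\|(|g|-t_i)_+\big\|_2\le2.
\]
The ball $B_Z$ has Euclidean radius at most $m_i^{-1/2}$. So Chevet's inequality (see \cite{TJ}) gives
\[
\E\|G\|\le2\big(m_i^{-1/2}\cdot m_i^{1/2}+\E\|g\|_{Z^*}\big)\le6.
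\]

For a fixed value of $G$, extend $uG$ to $W$ by \eqref{eqext}. Restricting the extension to the two factors of $W$, we obtain $uG=u'+u''$, where
\[
\|u'\colon\ell_1^n\to U_{i+1}\|\le C_0t_i\|G\|,\qquad\|u''\colon\ell_2^n\to U_{i+1}\|\le C_0\sqrt{m_i}\,\|G\|.
\]
By the Cauchy--Schwarz inequality and the cotype of $V$,
\[
\frac1n\sum_{r\le n}\|RuGe_r\|\le C_0t_i\|G\|+\frac c{\sqrt n}\,\ell(Ru'')\le C_0\|G\|\big(t_i+cK^{-1/2}\beta_{i+1}\big).
\]
The expectation of the left-hand side equals $\ell(Ru)$. Thus, with $C_1=6C_0$,
\[
\beta_i\le C_1t_i+C_1c\,2^{-(i+1)/2}\beta_{i+1}.
\]
Iteration gives
\begin{equation}\label{eqiter}
\beta_0\le\Gamma(c)+(C_1c)^k\sqrt{m/m_k}\;\beta_k,\qquad\Gamma(c):=\sum_{i\ge0}C_1t_i(C_1c)^i2^{-i(i+1)/4}<\infty.
\end{equation}

It remains to estimate $\beta_k$. Clearly $\beta_k\le\pi_2(R)$. For the second bound, let $Z\subset S_p^N$ be the Schatten pair of the tower, and identify $\ell_2^{m_k}$ with $Z$ under the Hilbert--Schmidt norm. By \eqref{eqFLM} and \eqref{eqext}, a contraction $u\colon\ell_2^{m_k}\to U_k$ extends to $\tilde u\colon S_p^N\to U_{k+1}$ with $\|\tilde u\|\le C_0\gamma^{-1}N^{-\delta}$. The matrix $(g_ig_j')_{i,j\le N}$ has rank one, so its expected norm in $S_p^N$ is at most $N$. Therefore
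\[
\ell(Ru)\le\E\big\|R\tilde u\big((g_{ij})\big)\big\|\le\alpha_N(V)\,\E\big\|R\tilde u\big((g_ig_j')\big)\big\|\le C_0\gamma^{-1}\alpha_N(V)N^{1-\delta}.
\]
Since $N\le2\sqrt{m_k/\gamma}$, we get $\beta_k\le C_2\alpha_N(V)m_k^{(1-\delta)/2}$. Substitute both bounds into \eqref{eqiter}.
\end{proof}

We now define modules $\{0\}=X_0\subset X_1\subset\ldots$. Stage $n$ consists of two steps.

First, attach the block of the free pair $\{0\}\subset\ell_2^n$. This gives
\[
X_n'=X_{n-1}\oplus_1\big(A\otimes\ell_2^n(D)\big).
\]
Define $v_n\colon\ell_2^n\to X_n'$ by $v_nh=\one\otimes h$. Then $\|a\cdot v_nh\|=\|a\|\|h\|$ for $a\in A$.

Second, take an operator $w_n\colon\ell_2^{m(n)}\to X_{n-1}$, to be specified below, and build a tower over it. The result is $X_n$. Denote the parameters of this tower by $k_n,p_n$ and its size by $N_n$. With $\Lambda_n=\max\{2,N_1,\ldots,N_{n-1}\}$, we first choose $p_n$ so close to $2$ that
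\begin{equation}\label{eqp}
\Lambda_n^{2/p_n-1}\le2.
\end{equation}
Then, writing $m=m(n)$ and $\delta=1/p_n-1/2$, we choose $k=k_n\ge n$ so large that
\begin{equation}\label{eqk}
n^{k+1}\Lambda_n\sqrt m\;m_k^{-\delta/2}\le1.
\end{equation}
This is possible because $m_k=2^{k(k+1)/2}m$.

At the end of stage $n$, choose a countable dense $\mathbb Q$-linear subspace $X_n^0\subset X_n$ that contains $X_{n-1}^0$ and the vectors $v_ne_i$. Call an operator $u$ defined on some $\ell_2^m$ \emph{rational} if all the vectors $ue_i$ belong to $\bigcup X_n^0$. By the usual enumeration, we arrange that every rational operator equals $w_n$ for infinitely many $n$.

Let $X$ be the completion of $\bigcup X_n$. It is a separable module and the limit of a chain starting from $\{0\}$. So Lemmas \ref{LemDaug} and \ref{LemHilb} apply to it, and $c(X)\le2Lc_0$ by Lemma \ref{LemChain}.

\begin{lemma}\label{LemNuc}
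Every $2$-summing operator on $X$ is nuclear.
\end{lemma}

\begin{proof}
Let $B\colon X\to X^{**}$ be a $2$-summing contraction. Recall that $c(X^{**})=c(X)$. Apply the first bound of Lemma \ref{LemTower} to the towers over a rational operator $w$. Since $k_n\to\infty$, we get $\ell(Bw)\le\Gamma(2Lc_0)\|w\|$. By density, \eqref{eqpi2} and homogeneity,
\begin{equation}\label{eqB}
\pi_2(B)\le C_3\|B\|\qquad\text{for every $2$-summing }B\colon X\to X^{**}.
\end{equation}

Let $\mathcal A$ be the closure of the finite rank operators in $L(X)$, and let $J\colon X^*\widehat\otimes_\pi X\to\mathcal A$ be the natural map. A functional $\varphi\in\mathcal A^*$ is an integral bilinear form. So the operator $B=J^*\varphi\in L(X,X^{**})$, given by $\langle Bx,x^*\rangle=\varphi(x^*\otimes x)$, is $1$-summing and hence $2$-summing. If $R\in L(X)$ has finite rank, then trace duality for $\pi_2$ (see \cite{DJT}) and \eqref{eqB} give
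\[
|\varphi(R)|=|\tr(R^{**}B)|\le\pi_2(R)\pi_2(B)\le C_3^2\|R\|\|B\|.
\]
Thus $J^*$ is bounded below and $J$ is onto. In other words, every operator in $\mathcal A$ is nuclear.

Finally, a $2$-summing operator on $X$ factors through a Hilbert space. By Lemma \ref{LemHilb} the second factor is compact, so it is a norm limit of finite rank operators. Hence the operator belongs to $\mathcal A$.
\end{proof}

\section{The main result}

\begin{theorem}\label{ThMain}
Let $A$ be a real unital Banach algebra which, as a Banach space, is finite-dimensional or isomorphic to $\ell_1$. Then there are a separable Banach space $X$ with the Daugavet property and a unital homomorphism $\pi\colon A\to L(X)$, which is an isomorphic embedding, such that
\[
L(X)=\pi(A)\oplus N(X)\qquad\text{and}\qquad K(X)=N(X).
\]
In particular, $L(X)/K(X)$ is isomorphic to $A$. If $A$ is linearly isometric to some $\ell_1(I)$ and $\|\one\|=1$, then $\|\pi(a)\|=\dist(\pi(a),K(X))=\|a\|$ for all $a\in A$.
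\end{theorem}

\begin{proof}
A sufficiently large multiple of an equivalent $\ell_1$-norm on $A$ is submultiplicative. So we may assume that $A$ is as in the previous section. Let $X$ be the space constructed there, and let $\pi(a)$ be the action of $a$. By Lemma \ref{LemDaug}, $X$ has the Daugavet property.

Let $a\in A$ and $K\in K(X)$. Choose unit vectors $h_n\in\ell_2^n$ and put $x_n=v_nh_n$. For $n\ne j$ we have $\|x_n-x_j\|=2\kappa$ and $\|\pi(a)(x_n-x_j)\|=2\|a\|$. Since a subsequence of $(Kx_n)$ converges,
\[
\|a\|/\kappa\le\|\pi(a)+K\|,\qquad\|\pi(a)\|\le\|a\|.
\]
In view of these inequalities, of \eqref{eqpi2} and of Lemma \ref{LemNuc}, it remains to prove the following: for every $T\in L(X)$ with $\|T\|\le1$ there is $a\in A$ such that
\begin{equation}\label{eqgoal}
\ell\big((T-\pi(a))u\big)\le C\|u\|\qquad\text{for all }m\text{ and all }u\colon\ell_2^m\to X,
\end{equation}
with $C$ independent of $m$ and $u$. Fix such a $T$.

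\smallskip
\emph{Step 1: $T$ almost preserves certain submodules.}
Let $H=\ell_2^m$ and $j\ge m$, and regard $H$ as a subspace of $\ell_2^j$. Let $u\colon H\to X_{j-1}$ be a rational contraction. Put
\[
w=u+v_j|_H,\qquad E=\hat w(A\otimes H)\subset X'_j.
\]
Then $w$ is rational and $\|w\|\le1+\kappa$. We claim that there is a linear map $M\colon H\to A\otimes H$ with
\begin{equation}\label{eqM}
\ell(Tw-\hat wM)\le C_4.
\end{equation}

Let $\rho\colon X_j'\to A\otimes H$ be the contraction that discards $X_{j-1}$, integrates over $\Omega$ and projects orthogonally onto $H$. Then $\rho\hat w=\Id$ and $\|\hat w\|\le2$. So $E$ is a closed submodule, and $\Id-\hat w\rho$ induces a linear lifting $X_j'/E\to X_j'$ of norm at most $3$.

Take $n>j$ with $w_n=w$. Let $E_n$ be the closed span of $E$ and of the images of all blocks of the $n$-th tower. Each of these blocks is attached along a map with range in the span of $E$ and the preceding blocks of the tower. By (Q1) and (Q2), we obtain two facts.
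\begin{itemize}
\item $\dist(x,E_n)=\dist(x,E)$ for all $x\in X_{n-1}$.
\item $X/E_n$ is the limit of a chain that starts from $X_j'/E$ and uses all later blocks \emph{except} those of the $n$-th tower.
\end{itemize}
By Lemma \ref{LemBlocks}(a), every block outside the $n$-th tower satisfies $\alpha_{N_n}(\W)\le c_0\Lambda_n$. Indeed, the earlier Schatten pairs have sizes at most $\Lambda_n$, and for the later ones $N_n^{2/p-1}\le2$ by \eqref{eqp}. Apply Lemma \ref{LemChain} first to $X'_j$ and then to $X/E_n$. With $c_1=12L^2c_0$, this gives
\[
c(X/E_n)\le c_1,\qquad\alpha_{N_n}(X/E_n)\le c_1\Lambda_n.
\]

Let $q_n\colon X\to X/E_n$ be the quotient map. Apply the second bound of Lemma \ref{LemTower} to $R=q_nT$, restricted to the space $U_{k_n+1}$ of the $n$-th tower. For $n\ge C_1c_1$, condition \eqref{eqk} yields
\[
\ell(q_nTw)\le(1+\kappa)\big(\Gamma(c_1)+C_2c_1/n\big).
\]
Let $n\to\infty$ through the stages at which $w_n=w$. By the first fact above, $\|q_nx\|\to\dist(x,E)$ for every $x\in X$. So the chaos $\xi=\sum g_iTwe_i$ satisfies
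\[
\E\dist(\xi,E)\le(1+\kappa)\Gamma(c_1).
\]

By (Q1), $X/E$ is the limit of a chain starting from $X_j'/E$. Decompose the image of $\xi$ in $X/E$ by Lemma \ref{LemChain}. Lift the term $\xi_0$ to $X$ by the linear lifting above, the terms $[\xi_i]$ in the obvious way, and the small remainder coefficientwise. We obtain a chaos $\xi'$ in $X$ such that $\xi-\xi'$ has coefficients in $E$ and $\E\|\xi'\|\le6L\,\E\dist(\xi,E)+1$. This proves \eqref{eqM}.

\smallskip
\emph{Step 2: on each rational operator, $T$ is close to an element of $A$.}
Let $u\colon H\to X$ be a rational contraction. Choose $j\ge m$ so large that $u(H)\subset X_{j-1}$ and that $\ell(Tu-u')\le1$ for some $u'\colon H\to X_{j-1}$. Put $v=v_j|_H$, and let $\mathcal G$ be the group of signed permutation matrices on $H$. Apply Step 1 to $v$ and to $uO+v$ for $O\in\mathcal G$. We get maps $M_0$ and $M_O$ as in \eqref{eqM}. Subtracting the two estimates gives
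\[
\ell\big(u'O-\widehat{uO}M_O-\hat v(M_O-M_0)\big)\le2C_4+1.
\]
The first two terms take values in $X_{j-1}$, and the third in the complementary $\ell_1$-summand of $X_j'$. Moreover, $\hat v$ is an isometry. Hence
\[
\ell\big(u'O-\widehat{uO}M_O\big)+\ell(M_O-M_0)\le2C_4+1.
\]
Since $\|\widehat{uO}\|\le1$, it follows that $\ell(TuO-\widehat{uO}M_0)\le2C_4+2$.

Write $M_0h=\sum_ib_i\otimes B_ih$, where the $B_i$ are $m\times m$ matrices and $\sum\|B_i\|<\infty$. By orthogonal invariance,
\[
\ell\Big(Tu-\sum_i\pi(b_i)\,u\,OB_iO^{-1}\Big)\le2C_4+2\qquad(O\in\mathcal G).
\]
The average of $OB_iO^{-1}$ over $\mathcal G$ equals $m^{-1}\tr(B_i)\,\Id_H$. So $a_u=m^{-1}\sum_i\tr(B_i)b_i\in A$ satisfies
\[
\ell\big((T-\pi(a_u))u\big)\le2C_4+2.
\]

\smallskip
\emph{Step 3: one element of $A$ serves all operators.}
Let $u$ be rational with $\|u\|\le\kappa$. Apply Step 2 to a suitable rational multiple of the operator $(h,h')\mapsto uh+v_nh'$. We obtain $a(u,n)\in A$ such that
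\[
\ell\big((T-\pi(a(u,n)))u\big)\le C_5,\qquad\ell\big((T-\pi(a(u,n)))v_n\big)\le C_5.
\]
Put $a_n=a(0,n)$. For $b\in A$ we have $\ell(\pi(b)v_n)\ge\frac12\|b\|\sqrt n$. Therefore
\[
\|a(u,n)-a_n\|\le4C_5/\sqrt n,\qquad\|a(v_k,n)-a_k\|\le4C_5/\sqrt k.
\]
Taking $u=v_k$ shows that $(a_n)$ is a Cauchy sequence. Let $a$ be its limit. Then $a(u,n)\to a$ for every $u$ as above, so $\ell((T-\pi(a))u)\le C_5$. Since rational operators are dense, \eqref{eqgoal} follows.
\end{proof}

\begin{corollary}\label{CorScalar}
There is a separable Banach space $X$ with the Daugavet property on which every operator has the form $\lambda\Id+S$ with $S$ nuclear. Every compact operator on $X$ is nuclear, and $X$ is extremely non-complex.
\end{corollary}

\begin{proof}
Take $A=\R$. If $T=\lambda\Id+S$, then $T^2=\lambda^2\Id+S'$ with $S'$ compact. By \eqref{eqDE}, $\|\Id+T^2\|=1+\lambda^2+\|S'\|=1+\|T^2\|$.
\end{proof}

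\begin{corollary}\label{CorMonoid}
For every countable monoid $\Sigma$ there is a separable Banach space $X$ with the Daugavet property whose Calkin algebra is isometric to the convolution algebra $\ell_1(\Sigma)$. Moreover:
\begin{enumerate}[(a)]
\item if $\Sigma$ is a group, then the group of surjective linear isometries of $X$ is $\{\pm1\}\times\Sigma$;
\item if $\Sigma$ is the free monoid on countably many generators, then every separable Banach algebra with a unit of norm one is isometric to a quotient algebra of $L(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{ThMain} to $A=\ell_1(\Sigma)$.

(a) The operators $\pm\pi(\delta_s)$, $s\in\Sigma$, are distinct surjective isometries. Conversely, let $T=\pi(a)+S$ be a surjective isometry. Then $a$ is invertible, $\|a\|\le1$ and $\|a^{-1}\|\le1$. Evaluating $a*a^{-1}$ at the neutral element gives $\|a\|_\infty\ge1$, so $a=\pm\delta_s$. Now $\pi(a)^{-1}T=\Id+S'$ is an isometry with $S'$ compact, and \eqref{eqDE} forces $S'=0$.

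(b) Send the generators to a dense sequence in the unit ball of the given algebra. This defines a homomorphism from $\ell_1(\Sigma)$ that is a metric quotient map. Compose it with $L(X)\to L(X)/K(X)$.
\end{proof}

The statement about operators carries over to complex scalars, although the renorming used below need not preserve the Daugavet property.

\begin{corollary}
Every complex unital Banach algebra $A$ that is finite-dimensional or linearly isomorphic to $\ell_1$ is isomorphic to the Calkin algebra of a separable complex Banach space, on which all compact operators are nuclear.
\end{corollary}

\begin{proof}
Apply Theorem \ref{ThMain} to $A$ regarded as a real algebra. The operator $J=\pi(i\one)$ makes $X$ a complex Banach space under the equivalent norm $\sup_t\|\pi(e^{it}\one)x\|$. All the operators $\pi(a)$ are complex-linear. If $T=\pi(a)+S$ is complex-linear, then so is $S$, and hence $S=\frac12(S-JSJ)$. Applying this formula to each term of a real nuclear representation of $S$ gives a complex nuclear representation.
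\end{proof}

\end{document}
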